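\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fb}{\overline{\mathbb{F}}_q}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
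\newcommand{\cB}{\mathcal{B}}

\begin{document}

\title[Chebotarev's theorem in automatic sets]{A note on Chebotarev's theorem in automatic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Chebotarev density theorem in every automatic subset of $\Fq[t]$ of dimension at least $3/4+\varepsilon$, for extensions tame at infinity and for any fixed, sufficiently large $q$. In particular, we count irreducible polynomials whose coefficients lie in an essentially arbitrary set of size $q^{3/4+\varepsilon}$, and we show that a finite automaton can compute a reciprocity law only if the law is abelian.
\end{abstract}
\maketitle

\section{Introduction}
The digits of an integer are expected to reveal nothing about its multiplicative structure beyond congruences, and finite automata (see \cite{AS} for background) offer one way to make this precise. Klurman and Kurlberg \cite{KK}, and independently Konieczny \cite{Kon}, settled a conjecture of Bell, Bruin and Coons \cite{BBC}: at large primes, an automatic multiplicative function agrees with a Dirichlet character or with zero. Konieczny, Lema\'nczyk and M\"ullner \cite{KLM} then classified such functions, and Bell and Smertnig \cite{BS} extended the classification to Mahler series.

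These results use the automaton at composite numbers, and they leave open two questions about the primes themselves. How many primes does a given automatic set contain? And if an automaton is required to be correct only at primes, can it compute something beyond characters, such as the splitting type in a non-abelian extension? We study both questions in $\Fq[t]$. We write $p$ for the characteristic, $\cM_n$ for the monic polynomials of degree $n$, and $P$ for a prime, that is, a monic irreducible polynomial.

\begin{definition}
A function $F$ on monic polynomials is \emph{automatic} if some finite automaton, on reading $c_0,\dots,c_{n-1}$, outputs $F(t^n+c_{n-1}t^{n-1}+\dots+c_0)$. A set $\cL$ is automatic if its indicator function is.
\end{definition}

Put $\cL_n=\cL\cap\cM_n$. For an infinite automatic set there are $\alpha\in[0,1]$ and an integer $\kappa\ge0$ such that
\[
0<\limsup_{n\to\infty}\frac{|\cL_n|}{N_n}<\infty,\qquad N_n:=(n+1)^\kappa q^{\alpha n}.
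\]
We call $\alpha$ the \emph{dimension} of $\cL$.

Over the integers, M\"ullner \cite{Mul}, building on Mauduit and Rivat \cite{MR}, proved a prime number theorem for a large class of automatic sets of positive density, and Maynard \cite{May} found primes with a missing digit. In $\Fq[t]$, M\'erai \cite{Mer} and Cheng \cite{Che} treated the Rudin--Shapiro function and other quadratic digital functions. Porritt \cite{Por} counted primes avoiding an arbitrary set of fewer than $\sqrt q/2$ coefficients; see also \cite{AL}. Coefficients in a multiplicative subgroup were studied in \cite{BSh,OS}, for $q$ large compared with $n$. We know of no earlier result for general sparse automatic sets, or for non-abelian extensions and general automata.

Call $K/\Fq(t)$ a \emph{$d$-extension} if it is tamely ramified at infinity and is the splitting field of some $\Phi\in\Fq[t,y]$ of total degree at most $d$ which is monic and separable in $y$. Tameness always holds when $p>d$. Let $G$ be the Galois group. A monic $f$ with no ramified prime factor has an Artin symbol $[f]\in G/[G,G]$. For a class function $\phi$ on $G$, let $\phi^{\ab}(f)$ be the mean of $\phi$ over the coset $[f]$, and put $\phi^{\ab}(f)=0$ for other $f$. The usual sieve model of the von Mangoldt function is
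\[
\Lambda_w(f)=\prod_{\deg P\le w}\frac{1_{P\nmid f}}{1-q^{-\deg P}}.
\]
Our main result says that this model, which involves only congruences, counts primes correctly.

\begin{theorem}\label{main}
Let $d\ge1$, $\varepsilon>0$ and $q\ge q_0(d,\varepsilon)$. Let $K/\Fq(t)$ be a $d$-extension, $\phi$ a class function on its Galois group, and $\cL$ an automatic set of dimension at least $3/4+\varepsilon$. Then, as $w\to\infty$,
\[
\limsup_{n\to\infty}\frac1{N_n}\Big|\,n\sum_{P\in\cL_n}\phi(\Fr_P)-\sum_{f\in\cL_n}\phi^{\ab}(f)\Lambda_w(f)\Big|\ll q^{-w/2}.
\]
\end{theorem}

Here $q$ is fixed, and $q_0$ depends neither on the automaton nor on the characteristic. For restricted coefficients the main term is explicit.

\begin{corollary}\label{digits}
Let $q$ and $K$ be as in Theorem \ref{main}, with $K$ unramified at $t$ and with constant field $\Fq$. Suppose that $S\subset\Fq$ has at least $q^{3/4+\varepsilon}$ elements and lies in no coset of a proper additive subgroup. Then the number of primes of degree $n$ with all non-leading coefficients in $S$ and with Frobenius in a given conjugacy class $\mathcal C$ is asymptotic to
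\[
\frac{|\mathcal C|}{|G|}\cdot\frac q{q-1}\cdot\frac{|S\setminus\{0\}|}{|S|}\cdot\frac{|S|^n}n .
\]
\end{corollary}

For example, over each large finite field there are infinitely many primes all of whose coefficients are squares. The second question is answered by the next theorem. Its hypothesis on complexity (Definition \ref{complexity}) covers Artin representations, elliptic curves in characteristic $p\ge5$, and their symmetric powers.

\begin{theorem}\label{orth}
Let $q\ge q_0(d)$, and let $\chi(P)$ be the Frobenius traces of an irreducible sheaf of rank at least $2$ and complexity at most $d$. If $F$ is computed by an automaton with $W$ states and $|F|\le1$, then
\[
\sum_{\deg P=n}\chi(P)F(P)\ll_{q,d}Wq^{40n/41}.
\]
\end{theorem}

\begin{corollary}\label{reciprocity}
Let $q\ge q_0(d)$ and let $\phi$ be a class function on the Galois group $G$ of a $d$-extension. Then $\phi(\Fr_P)$ agrees with an automatic function at all but $o(q^n/n)$ primes of degree $n$ if and only if $\phi$ factors through $G/[G,G]$.
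\end{corollary}

Expanding $F$ in characters can cost a factor $q^{n/2}$, which is all that the Riemann Hypothesis saves. Our new ingredient is that pair correlations of primes have nearly the same mean on \emph{every} short interval as on all of $\cM_n$ (Proposition \ref{short}). We compare these means geometrically, without evaluating either of them.

The general method, which controls high cohomology by the dimension of a singular locus, is due to Hooley and Katz \cite{Hoo}. Hast and Matei \cite{HM} and Sawin \cite{Saw} applied it to short intervals, and both our scaling of the roots and our use of representations of symmetric groups follow them. The role of tameness at infinity appears in \cite{BGKS}. Our local analysis adapts a division trick of Drinfeld \cite{Dri} and the polynomial normal form of Levinson \cite{Lev}.

\section{Proof of the main result}
Fix a prime $\ell\ne p$ and an isomorphism $\Ql\cong\mathbb C$. Cohomology is always taken over $\Fb$. Let $M$ be monic and let $U=\operatorname{Spec}\Fq[t,1/M]$.

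\begin{definition}\label{complexity}
A lisse $\Ql$-sheaf $\rho$ on $U$ has \emph{complexity at most $d$} if:
\begin{itemize}
\item it is pure of weight $0$ and tame at infinity;
\item its rank, its Swan conductors and $\deg M$ are at most $d$;
\item over $\Fb$, each of $\rho,\rho^\vee$ is, up to shift, a direct summand of $R\pi_!\Ql$ for some $\pi:V\to U$, where $V\subset U\times\A^d$ is defined by equations of degree at most $d$.
\end{itemize}
\end{definition}

Each irreducible representation of the Galois group of a $d$-extension has complexity $O_d(1)$. Indeed, take for $M$ the discriminant of $\Phi$, made monic, and for $V$ the scheme of orderings of the roots of $\Phi$. The conductor--discriminant formula, applied to the faithful permutation representation on the roots, bounds all ramification breaks.

From now on $C$ denotes a constant, possibly changing from line to line, which depends \emph{only on $d$}. Implied constants may also depend on $q$. We assume $q>4$.

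Let $\rho$ have complexity at most $d$. Extend its traces $\chi(P)$ completely multiplicatively, with $\chi(P)=0$ for $P\mid M$. We define a function $g$ on $\cM_n$ in two cases.
\begin{itemize}
\item If $\rho$ is irreducible of rank at least $2$, let $g=n\chi 1_{\rm prime}$.
\item If $\rho=\Ql$ and $M=1$, let $g=n1_{\rm prime}-\Lambda^\sharp$, where
\[
\Lambda^\sharp(f)=-\sum_{E\mid f,\ \deg E\le n/4}\mu(E)\deg E.
\]
\end{itemize}
All divisors are monic. For $i+j\le n$, put
\[
g_{i,j}(f)=\sum_{\substack{E_1E_2\mid f\\ \deg E_1=i,\ \deg E_2=j}}\mu(E_1)\mu^2(E_1E_2)\chi(E_1E_2).
\]
Then $|g_{i,j}|\le C^n$, and
\begin{equation}\label{decomp}
n\chi1_{\rm prime}=-\sum_{i\le n}i\,g_{i,n-i}\quad\text{and, in the second case,}\quad \Lambda^\sharp=-\sum_{i\le n/4}i\,g_{i,0}.
\end{equation}

\subsection{Preparatory lemmas.}
For $\theta\in\Fq((1/t))$, let $e(\theta)$ be a fixed non-trivial additive character of $\Fq$ evaluated at the coefficient of $t^{-1}$, and let $|\theta|=q^{\deg\theta}$. With $c_Q(f)=\sum_{a\bmod Q,\,(a,Q)=1}e(af/Q)$, we have
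\[
\Lambda^\sharp=\sum_Q\lambda_Qc_Q,\qquad \lambda_Q=-\sum_{Q\mid E,\ \deg E\le n/4}\frac{\mu(E)\deg E}{|E|}.
\]
Note that $\lambda_Q=0$ unless $Q$ is squarefree and $\deg Q\le n/4$. The series
\[
Z(u)=\sum_{Q\mid E}\mu(E)u^{\deg E}=\mu(Q)(1-qu)\prod_{P\mid Q}\frac{u^{\deg P}}{1-u^{\deg P}}
\]
satisfies $-q^{-1}Z'(q^{-1})=\mu(Q)/\varphi(Q)$, and $|Z|\le1+q$ on $|u|=1/2$. Cauchy's estimate therefore gives, uniformly in $Q$,
\begin{equation}\label{lambda}
\lambda_Q=\frac{\mu(Q)}{\varphi(Q)}+O\big(n(2/q)^{n/4}\big).
\end{equation}
Our first lemma follows an argument of Hayes \cite{Hay}.

\begin{lemma}\label{fourier}
Uniformly in $\theta$, we have
\[
\widehat g(\theta):=q^{-n}\sum_{f\in\cM_n}g(f)e(\theta f)\ll C^nq^{-n/4}.
\]
\end{lemma}
\begin{proof}
Put $m=\lfloor n/2\rfloor$. By Dirichlet's theorem, $\theta=a/Q+\beta$ with $(a,Q)=1$, $j=\deg Q\le m$ and $|\beta|<q^{-j-m}$. For $f\in\cM_n$ prime to $Q$, the value $e(\theta f)$ depends only on $f\bmod Q$ and the $n-j-m$ coefficients below the leading one. These data form a ray class group $J$ of order at most $q^{n-m}$. Thus $e(\theta f)$ is a combination of characters $\omega$ of $J$, with coefficients of total modulus at most $|J|^{1/2}\ll q^{n/4}$. The trivial character has coefficient $I(\beta)\mu(Q)/\varphi(Q)$, where $I(\beta)=q^{-n}\sum_{f\in\cM_n}e(\beta f)$.

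Each $\omega$ corresponds to a rank one sheaf whose conductor has degree $O(n)$. If $\rho$ is irreducible of rank at least $2$, then $\rho\otimes\omega$ has no geometric coinvariants, since it would otherwise be an irreducible representation of an abelian group. Deligne's theorem \cite{Del} and the Euler--Poincar\'e formula give
\[
n\sum_{\deg P=n}\chi(P)\omega(P)\ll nq^{n/2}.
\]
This settles the first case.

In the second case the same bound holds for $\omega\neq1$, so the transform of $n1_{\rm prime}$ is $I(\beta)\mu(Q)/\varphi(Q)+O(nq^{-n/4})$. The transform of $\Lambda^\sharp$ is exactly $\lambda_QI(\beta)$. Indeed, $I(\gamma)=0$ unless $\gamma$ is at distance less than $q^{-n}$ from $\Fq[t]$, whereas any fraction other than $a/Q$ with denominator of degree at most $m$ is at distance at least $q^{-j-m}\ge q^{-n}$ from $\theta$. Now use \eqref{lambda}.
\end{proof}

We next realize $g_{i,j}$ as a trace function. Put $r=i+j$, and consider the scheme of tuples $(f,z_1,\dots,z_r)$ with $f\in\cM_n$ and with $z_1,\dots,z_r\in U$ distinct zeros of $f$. Its projection $\pi$ to the affine space $\cM_n$ is quasi-finite. Let $\cK_r=\pi_!\rho^{\boxtimes r}$, and let $\cK_{i,j}$ be the direct summand on which $\mathfrak S_i\times\mathfrak S_j$ acts by $\operatorname{sgn}\otimes1$. Its stalk at $f$ is
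\[
\bigoplus_{Z_1,Z_2}\det\big(\Ql^{Z_1}\big)\otimes\bigotimes_{z\in Z_1\cup Z_2}\rho_z,
\]
where $Z_1,Z_2$ run over disjoint sets of zeros of $f$ in $U$, of sizes $i$ and $j$. Frobenius permutes the zeros of a squarefree $E_1$ of degree $i$ with sign $(-1)^i\mu(E_1)$. Hence $\cK_{i,j}$ has trace function $(-1)^ig_{i,j}$. Define $\cK'_{r'}$ and $\cK'_{i',j'}$ in the same way from $\rho^\vee$.

Fix $1\le k<n$, a polynomial $h\in\cM_n$, and $b\ne0$ with $\deg b<n$. Consider the interval and the sheaf
\[
\mathcal I=\{h+a:\deg a<k\},\qquad \cF=\cK_{i,j}\otimes[f\mapsto f+b]^*\cK'_{i',j'}.
\]
The sheaf $\cF$ is punctually pure of weight $0$, and its trace function is $(-1)^{i+i'}g_{i,j}(f)\overline{g_{i',j'}(f+b)}$.

\begin{lemma}\label{betti}
The spaces $H^*_c(\mathcal I,\cF)$ and $H^*_c(\cM_n,\cF)$ have dimension at most $C^n$.
\end{lemma}
\begin{proof}
We treat $\mathcal I$; the same proof works for $\cM_n$. Let $V,V'$ be the schemes that Definition \ref{complexity} attaches to $\rho,\rho^\vee$. Since $H^*_c(\Gm)$ is non-zero in degrees $1$ and $2$, the direct image with compact supports from $V\times\Gm$ has both an odd and an even shift of $\rho$ as direct summands. The same holds for $V'$ and $\rho^\vee$.

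Let $\Omega$ parametrize a polynomial $f\in\mathcal I$, an ordered list of $r$ points of $V\times\Gm$ above distinct zeros of $f$, and an ordered list of $r'$ points of $V'\times\Gm$ above distinct zeros of $f+b$. The group $\Gamma=\mathfrak S_i\times\mathfrak S_j\times\mathfrak S_{i'}\times\mathfrak S_{j'}$ acts freely on $\Omega$. In the K\"unneth formula, select the odd shift in the factors permuted by $\mathfrak S_i$ and $\mathfrak S_{i'}$, and the even shift in the others. The Koszul sign rule then shows that $H_c^*(\mathcal I,\cF)$ is, up to shift, a direct summand of $H^*_c(\Omega)^\Gamma=H_c^*(\Omega/\Gamma)$.

A point of $\Omega/\Gamma$ consists of $f\in\mathcal I$, a factorization $f=E_1E_2E_3$ with $E=E_1E_2$ squarefree and prime to $M$, a section of $V\times\Gm$ over $\{E=0\}$, and similar data for $f+b$. The section is given by $O_d(1)$ polynomials of degree less than $r$ which satisfy $O_d(1)$ congruences modulo $E$. The condition on $E$ says that $M\,dE/dt$ is invertible modulo $E$.

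Take as variables the coefficients of all these polynomials, of this inverse, and of the quotients in the congruences. The inverse and the quotients are uniquely determined. This embeds $\Omega/\Gamma$ in $\A^{O_d(n)}$ as a closed subscheme defined by equations of degree $O_d(1)$. By a theorem of Wan and Zhang \cite[\S1.1]{WZ}, a closed subscheme of $\A^N$ defined by equations of degree at most $\delta$ has $\dim H_c^*\le3(24\delta+12)^N$. The lemma follows.
\end{proof}

To compare $\mathcal I$ with $\cM_n$, we turn both into cones. For a non-zero polynomial $E$, write $E_s(t)=s^{\deg E}E(t/s)$, which is a monomial in $t$ when $s=0$. Let
\[
X=\{(s,a):s\in\A^1,\ \deg a<n\},\qquad Y=\{(s,a)\in X:\deg a<k\}.
\]
Let $\iota:Y\to X$ be the inclusion, of codimension $c=n-k$. On $X$ we have the two monic polynomials
\[
F_1=h_s+a,\qquad F_2=F_1+\eta\, b_s,\qquad\text{where }\eta=s^{n-\deg b}.
\]
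For $s\ne0$ put $f=s^{-n}F_1(st)$, so that $f+b=s^{-n}F_2(st)$. The coordinates $(s,f)$ identify the parts of $X$ and $Y$ where $s\neq0$ with $\Gm\times\cM_n$ and $\Gm\times\mathcal I$. Let $\cG$ be the pullback of $\cF$ to $\Gm\times\cM_n$, extended by zero to $X$. We shall show that the purity morphism
\[
\gamma:\iota^*\cG(-c)[-2c]=\iota^*\cG\otimes\iota^!\Ql\longrightarrow\iota^!\cG
\]
is an isomorphism outside a small set.

Let $x=(s,a)\in Y(\Fb)$. For a zero $z$ of $F_1F_2$, put $m_\nu=\ord_zF_\nu$, and call $z$ \emph{fixed} if it is a zero of $tM_sb_s$. If $s\neq0$, every common zero of $F_1$ and $F_2$ is fixed. If $s=0$, then $F_1=F_2$ and only $z=0$ can be fixed. We divide the zeros into three classes and assign weights.
\begin{itemize}
\item $z$ is \emph{simple} if it is not fixed and $m_1,m_2\le1$. Put $\wt(z)=0$.
\item $z$ is \emph{mild} if $s=0$, $z\ne0$, $m_1\ge2$, and the $t$-derivative of $F_1/b_s$ vanishes at $z$ to order at most $m_1$. Put $\wt(z)=m_1$.
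\item Otherwise $z$ is \emph{special}. Put $\wt(z)=m_1+m_2$.
\end{itemize}
Let $\wt(x)$ be the sum of these weights.

\begin{lemma}\label{dimension}
For each $s\in\Fb$, the set of $a$ with $\deg a<k$ and $\wt(s,a)>k$ has dimension at most $k/2+1$.
\end{lemma}
\begin{proof}
We claim that a zero $z$ of weight $v>0$ imposes at least $v/2$ independent affine-linear conditions on $a\bmod(t-z)^v$, and at least $v/2+1$ if $z$ is not fixed.

If $z$ is fixed, vanishing to order $\max(m_1,m_2)\ge v/2$ suffices. If $z$ is not fixed, and either $s\ne0$ or $z$ is mild, then one of the $F_\nu$ vanishes to order $v\ge2$, and $v\ge v/2+1$. In the remaining case $s=0$ and $v=2m$, where $m=m_1\ge2$. Write $F_1/b_s=\sum_{l\ge m}r_l(t-z)^l$. Since $z$ is not mild, we have $mr_m=(m+1)r_{m+1}=0$, whence $p\mid m$ and $r_{m+1}=0$. This gives $m+1$ conditions modulo $(t-z)^{m+2}$, and $m+2\le v$. The claim follows.

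If $\wt(s,a)>k$, choose some zeros of total weight $k'\le k$ and one further zero $z_0$ with $k'+\wt(z_0)>k$. At $z_0$, retain only the condition that one of the $F_\nu$ vanishes to order at least $\lceil(k-k')/2\rceil$. The moduli now have total degree at most $k$, so all the conditions are independent by the Chinese remainder theorem. If $u$ of the chosen zeros other than $z_0$ are not fixed, there are at least $k/2+u$ conditions, while the positions of the zeros depend on at most $u+1$ parameters. There are finitely many choices of the discrete data, so the dimension is at most $k-(k/2+u)+u+1$.
\end{proof}

\begin{lemma}\label{purity}
If $\wt(x)\le k$, then $\gamma$ is an isomorphism at $x$.
\end{lemma}
\begin{proof}
As $\gamma$ is functorial, we may replace $\cK_{i,j},\cK'_{i',j'}$ by $\cK_r,\cK'_{r'}$. Reducing lattices in $\rho,\rho^\vee$ and using Nakayama's lemma, we may also assume that the coefficients form a finite field of characteristic $\ell$. We work over $\Fb$ and pass freely to \'etale neighbourhoods.

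By relative purity \cite[XVI, \S3]{SGA}, it suffices to find, near $x$, a morphism $X\to T'$ such that $X$ and $Y$ are both smooth over $T'$ and $\cG$ is pulled back from $T'$. The scheme $T'$ is allowed to be singular.

\emph{Special zeros.} At $x$, let $D_\nu$ be the monic factor of $F_\nu$ formed by its special zeros, with their multiplicities. Put $\delta=\deg D_1D_2\le k$. Consider the scheme of all $(s,a,D_1,D_2)$ in which $D_\nu$ is a monic divisor of $F_\nu$ of the given degree. By Hensel's lemma it is \'etale over $X$ at our point. Write
\[
a=a_0+D_1D_2a_1,\qquad\deg a_0<\delta.
\]
The conditions $D_\nu\mid F_\nu$ do not involve $a_1$, and so define a scheme $T$ of quadruples $(s,a_0,D_1,D_2)$. Thus, \'etale locally, the pair $Y\subset X$ is
\[
T\times\{\deg a_1<k-\delta\}\subset T\times\{\deg a_1<n-\delta\}.
\]

\emph{Mild zeros.} Let $z$ be mild, of multiplicity $m$, and put $\tau=t-z$. Near $x$, let $E_\nu$ be the monic factor of $F_\nu$ which specializes to $\tau^m$. Let $\mathcal R=\mathcal O_X[t]/(E_1E_2)$ and $R=F_1/b_s\in\mathcal R$. Then
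\[
\mathcal R/(R)=\mathcal O_X[t]/(E_1),\qquad \mathcal R/(R+\eta)=\mathcal O_X[t]/(E_2).
\]
At $x$ the algebra is $\Fb[\tau]/(\tau^{2m})$, and $R=\Psi_0(\tau)$ for a monic polynomial $\Psi_0$ of degree $2m$. Since $z$ is mild, $u_z:=\ord_0\Psi_0'\le m$. Consider the equation
\begin{equation}\label{normal}
\Psi(y)=R,\qquad\text{where }\Psi(y)=\Psi_0(y)+\sum_{l<u_z}\xi_ly^l,
\end{equation}
in the unknowns $y\in\mathcal R$ and $\xi_l\in\mathcal O_X$. At $x$ it has the solution $y=\tau$, $\xi=0$. Its linearization there,
\[
(\dot y,\dot\xi)\mapsto\Psi_0'(\tau)\dot y+\sum_{l<u_z}\dot\xi_l\tau^l,
\]
is surjective, so the solution extends to an \'etale neighbourhood of $x$.

By Nakayama's lemma, $y$ generates $\mathcal R$. It therefore embeds $\{E_1=0\}$ and $\{E_2=0\}$ into the components through $0$ of $\{\Psi=0\}$ and $\{\Psi+\eta=0\}$, respectively. All four schemes are finite flat of degree $m$ over $X$, so these embeddings are isomorphisms.

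\emph{Smoothness.} The functions $\xi_l$, for all mild $z$, define a $T$-morphism
\[
X\longrightarrow T'=T\times\prod_z\A^{u_z}.
\]
Since $X$ and $Y$ are smooth over $T$, their smoothness over $T'$ can be checked on the tangent space of the fibre through $x$. Along a tangent vector $\dot a_1$, the product $E_1E_2$ remains divisible by $\tau^m$ to first order. We may thus differentiate \eqref{normal} modulo $\tau^{u_z}$, which gives
\[
\sum_{l<u_z}\dot\xi_l\tau^l\equiv D_1D_2\dot a_1/b_s\pmod{\tau^{u_z}}.
\]
Here $D_1D_2/b_s$ is a unit at $z$, and $\sum_zu_z\le\wt(x)-\delta\le k-\delta$. By the Chinese remainder theorem, the differential is already surjective on the vectors with $\deg\dot a_1<k-\delta$. Hence both $X$ and $Y$ are smooth over $T'$ at $x$.

\emph{The sheaf.} Let $\widetilde\rho$ be the pullback of $\rho$ under $(s,t)\mapsto t/s$ to the set $sM_s(t)\neq0$, extended by zero, and define $\widetilde{\rho^\vee}$ likewise. The sheaf $\cG$ is built from the finite $X$-schemes $\{F_1=0\}$ and $\{F_2=0\}$, the sheaves $\widetilde\rho$ and $\widetilde{\rho^\vee}$ on them, and the open set $s\ne0$. The construction commutes with base change. So it suffices to show that, near $x$, the component of $\{F_\nu=0\}$ at each zero $z$ is pulled back from $T'$ together with its sheaf.

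For special $z$, the component is a part of $\{D_\nu=0\}$, which comes from $T$ together with its functions $s$ and $t$. For simple $z$ it is a copy of $X$, and for mild $z$ it comes from $T'$ by \eqref{normal}. In these last two cases the sheaf is locally constant if $s(x)\neq0$. If $s(x)=0$, it is the pullback under $s/t$ of the local monodromy at infinity, extended by zero. By tameness, this monodromy factors through a Kummer cover of some degree $N$ prime to $p$. As $z\ne0$, the unit $t$ has an $N$-th root on the component. The sheaf is therefore isomorphic to the pullback under $s$, which comes from $T$.
\end{proof}

\subsection{Concluding the proof.}
We can now compare short and long averages. For $\deg b<n$, put
\[
\Delta(b)=q^{-n}\sum_{f\in\cM_n}g(f)\overline{g(f+b)}.
\]

\begin{proposition}\label{short}
For $1\le k<n$, $h\in\cM_n$ and $b\ne0$ with $\deg b<n$, we have
\[
q^{-k}\sum_{\deg a<k}g(h+a)\overline{g(h+a+b)}=\Delta(b)+O(C^nq^{-k/4}).
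\]
\end{proposition}
\begin{proof}
By \eqref{decomp}, it suffices to compare the means of the trace function $t_\cF$ over $\mathcal I$ and over $\cM_n$.

The group $\Gm$ acts linearly on $X$, with positive weights, by
\[
(s,a(t))\mapsto(\lambda s,\lambda^na(t/\lambda)).
\]
It preserves $Y$ and the coordinate $f$, so $\cG$ and $\iota^!\cG$ are equivariant. We use the contraction principle (\cite{Bra}, \cite[Theorem B]{Ric}): for an equivariant complex on a vector space with positive weights, the natural map from its costalk at the origin to its compactly supported cohomology is an isomorphism. The complexes $\cG$ and $\iota^!\cG$ have the same costalk at the origin, so
\[
H^*_c(Y,\iota^!\cG)\cong H^*_c(X,\cG).
\]

Let $\mathcal E$ be the cone of $\gamma$. By Lemmas \ref{dimension} and \ref{purity}, its support has dimension at most $k/2+2$. The sheaf $\cG$ lies in ${}^pD^{\le n+1}$. As $Y$ is cut out by $c$ equations, $\iota^!$ raises perverse degrees by at most $c$ \cite[4.1.10]{BBD}. Thus $\iota^!\cG$ lies in ${}^pD^{\le n+1+c}$. So does $\iota^*\cG[-2c]$, since $\dim Y=n+1-c$, and hence so does $\mathcal E$. If $\mathcal H^l(\mathcal E)\neq0$ has support of dimension $\sigma$, it follows that
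\[
l+2\sigma\le n+1+c+\sigma\le2n+3-k/2.
\]
Therefore $H^l_c(Y,\mathcal E)=0$ for $l>2n+3-k/2$, and we obtain Frobenius-equivariant isomorphisms
\[
H_c^{l-2c}(Y,\cG)(-c)\cong H^l_c(X,\cG)\qquad(l>2n+4-k/2).
\]

In the remaining degrees both sides have weights at most $l$, by \cite{Del}. Their total dimension is at most $C^n$, by Lemma \ref{betti} and the K\"unneth formula. The trace formula now gives
\[
(q-1)\Big|q^{n-k}\sum_{f\in\mathcal I}t_\cF(f)-\sum_{f\in\cM_n}t_\cF(f)\Big|\le C^nq^{n+2-k/4},
\]
as required.
\end{proof}

\begin{proposition}\label{bilinear}
Let $1\le k<n$, let $\cA$ be a set of polynomials of degree less than $k$, let $\cB\subset\cM_{n-k}$, and let $|v(B)|\le1$. Then
\[
\Big|\sum_{A\in\cA}\sum_{B\in\cB}v(B)g(A+t^kB)\Big|^2\ll C^nq^k|\cA|\big(q^{-k/4}|\cB|^2+q^{n/4}|\cB|^{3/2}\big).
\]
\end{proposition}
\begin{proof}
Apply Cauchy--Schwarz in $A$, extend the sum to all $A$ of degree less than $k$, and expand the square. The terms $B=B'$ contribute at most $C^nq^k|\cA||\cB|$. By Proposition \ref{short}, the others contribute
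\[
\ll q^k|\cA|\sum_{B\ne B'\in\cB}\big(C^nq^{-k/4}+|\Delta(t^k(B'-B))|\big).
\]
Parseval's identity and Lemma \ref{fourier} give
\[
\sum_{\deg b<n}|\Delta(b)|^2\le\sup_\theta|\widehat g(\theta)|^2\sum_{f\in\cM_n}|g(f)|^2\ll C^nq^{n/2}.
\]
For each $B$, Cauchy--Schwarz therefore bounds the sum of $|\Delta(t^k(B'-B))|$ over $B'\in\cB$ by $O(C^nq^{n/4}|\cB|^{1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orth}]
Take $k=\lfloor n/5\rfloor$, and sort the polynomials $A$ by the state reached after reading their $k$ coefficients. On each of the at most $W$ classes, $F(A+t^kB)$ depends only on $B$. Proposition \ref{bilinear} gives $\sum_{f\in\cM_n}g(f)F(f)\ll WC^nq^{39n/40}$, which suffices when $q$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Implied constants may now depend on $\cL$, $K$ and $\phi$. Let $\cL'$ be $\cL$ or a fixed automatic subset of it. In an automaton for $\cL'$, discard the states that lie on no accepting path. A word leading from one remaining state to another becomes an accepted word on adding a fixed prefix and suffix. Hence there are $O(N_m)$ such words of length $m$.

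With $k=\lfloor n/5\rfloor$, the set $\cL'_n$ is thus a disjoint union of $O(1)$ sets $\cA+t^k\cB$ with $|\cA|\ll N_k$ and $|\cB|\ll N_{n-k}$. The two terms in Proposition \ref{bilinear} are then
\[
\ll C^nq^{2\alpha n-(\alpha-3/4)n/5}\qquad\text{and}\qquad\ll C^nq^{2\alpha n-3(\alpha-3/4)n/5}.
\]
Choosing $q_0$ with $q_0^{\varepsilon/10}>C$, we obtain
\begin{equation}\label{small}
\sum_{f\in\cL'_n}g(f)\ll C^nq^{(\alpha-\varepsilon/10)n}=o(N_n).
\end{equation}

Expand $\phi$ in irreducible characters. By \eqref{small}, those of degree at least $2$ contribute $o(N_n)$. Those of degree $1$ sum to $\phi^{\ab}$ on unramified primes. By class field theory and tameness at infinity, $[f]$ depends only on $\deg f\bmod|G|$ and on $f$ modulo a fixed polynomial $\mathfrak f$ composed of ramified primes. So $\phi^{\ab}$ is automatic, and we may split $\cL$ along its level sets. By the second case of \eqref{small}, it remains to prove that
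\begin{equation}\label{major}
\limsup_{n\to\infty}\frac1{N_n}\Big|\sum_{f\in\cL'_n}\big(\Lambda^\sharp(f)-\Lambda_w(f)\big)\Big|\ll q^{-w/2}.
\end{equation}

Let $j\le n/4$, and write $f=A_1+t^{2j}A_2+t^{4j}B$ with $\deg A_1,\deg A_2<2j$. After fixing the states at the two cuts, the three parts range independently over sets $\cA_1,\cA_2,\cB$ with $|\cA_1|,|\cA_2|\ll N_{2j}$ and $|\cB|\ll N_{n-4j}$.

Let $\theta$ run over the reduced fractions $a/Q$ modulo $\Fq[t]$ with $Q$ squarefree of degree $j$. Distinct fractions with denominators of degree at most $j$ induce distinct characters of the group $\{\deg A<2j\}$. Also, the map $\theta\mapsto t^{2j}\theta$ is at most $q$-to-one, because $t^2\nmid Q$. By Parseval's identity,
\[
\sum_\theta\Big|\sum_{A\in\cA_1}e(\theta A)\Big|^2+\sum_\theta\Big|\sum_{A\in\cA_2}e(t^{2j}\theta A)\Big|^2\ll q^{2j}N_{2j}.
\]
Using Cauchy--Schwarz, and summing trivially over $B$, we get
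\begin{equation}\label{sieve}
\sum_{\deg Q=j}\mu^2(Q)\Big|\sum_{f\in\cL'_n}c_Q(f)\Big|\ll q^{2j}N_{2j}N_{n-4j}\ll(j+1)^\kappa q^{(1/2-2\varepsilon)j}N_n.
\end{equation}

By \eqref{lambda} and \eqref{sieve}, replacing $\lambda_Q$ by $\mu(Q)/\varphi(Q)$ for $\deg Q\le n/4$ changes the sum of $\Lambda^\sharp$ by $O(n(2/q)^{n/4}q^{n/8}N_n)$. This is $o(N_n)$, as $q>4$. On the other hand,
\[
\Lambda_w=\sum_{Q\,\mid\,\prod_{\deg P\le w}P}\frac{\mu(Q)}{\varphi(Q)}c_Q.
\]
For large $n$, the two expansions agree on all $Q$ of degree at most $w$, and neither involves a $Q$ of degree above $n/4$. Since $1/\varphi(Q)\ll(j+1)q^{-j}$ for $\deg Q=j$, the bound \eqref{sieve} shows that the left side of \eqref{major} is
\[
\ll\sum_{j>w}(j+1)^{\kappa+1}q^{-(1/2+2\varepsilon)j}\ll q^{-w/2}.\qedhere
\]
\end{proof}

\subsection{Restricted coefficients and reciprocity laws.}
We finally deduce the two corollaries.

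\begin{proof}[Proof of Corollary \ref{digits}]
Let $\cL$ consist of the monic polynomials with non-leading coefficients in $S$, so that $N_n=|S|^n$. Fix a large $w$ and put $Q=\mathfrak f\prod_{P\ne t,\,\deg P\le w}P$, which is prime to $t$.

For $a\not\equiv0\bmod Q$, the coefficient of $t^{-1}$ in $at^i/Q$ is a periodic function of $i$ that is not identically zero. Every non-trivial additive character has mean of modulus less than $1$ on $S$. Hence, as $n\to\infty$, the residue modulo $Q$ of a random $f\in\cL_n$ becomes uniform and independent of $f(0)$.

As this residue runs over the units, with the degree fixed, $[f]$ is uniformly distributed on a coset of the subgroup of $G/[G,G]$ generated by the inertia groups at finite primes. The fixed field of that subgroup is unramified over $\A^1$ and tame at infinity. It is therefore a constant field extension, and so is trivial. Thus $[f]$ is uniform on $G/[G,G]$. For $\phi=1_{\mathcal C}$, the mean of $\phi^{\ab}\Lambda_w$ over $\cL_n$ tends to
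\[
\frac{|\mathcal C|}{|G|}\cdot\frac q{q-1}\cdot\frac{|S\setminus\{0\}|}{|S|}.
\]
Now let $w\to\infty$ in Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{reciprocity}]
We have seen that $\phi^{\ab}$ is automatic, which gives one direction. Conversely, suppose that $\phi(\Fr_P)$ agrees with an automatic function as stated, and let $\chi$ be an irreducible character of $G$ of degree at least $2$. Theorem \ref{orth} gives $\sum_{\deg P=n}(\phi\overline\chi)(\Fr_P)=o(q^n/n)$. By Chebotarev's theorem in its Dirichlet density form, $\langle\phi,\chi\rangle=0$. So $\phi$ is a combination of characters of degree $1$.
\end{proof}

\begin{remark}
The constant $3/4$ in Theorem \ref{main} cannot be replaced by a number below $1/2$. For even $q$, the squares of monic polynomials form an automatic set of dimension $1/2$ which contains no primes, although $\Lambda_w$ has mean $1$ on it in large even degree. Dimensions between $1/2$ and $3/4$ remain open. We need $q$ large in order to absorb the factors $C^n$, so our method does not reach small finite fields, and it does not apply to the integers.
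\end{remark}

\begin{thebibliography}{BGKS}
\bibitem[AS]{AS} J.-P. Allouche and J. Shallit, \emph{Automatic sequences}, Cambridge University Press, 2003.
\bibitem[AL]{AL} J. Ar\'evalo and M. Lal\'in, Irreducible polynomials with restricted digits in base $b(T)$, arXiv:2609.25367.
\bibitem[BGKS]{BGKS} L. Bary-Soroker, O. Gorodetsky, T. Karidi and W. Sawin, Chebotarev density theorem in short intervals for extensions of $\mathbb F_q(T)$, arXiv:1810.06201.
\bibitem[BSh]{BSh} L. Bary-Soroker and R. Shmueli, Irreducibility of polynomials with square coefficients over finite fields, \emph{Finite Fields Appl.} 109 (2026), 102714.
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, Faisceaux pervers, \emph{Ast\'erisque} 100 (1982).
\bibitem[BBC]{BBC} J. Bell, N. Bruin and M. Coons, Transcendence of generating functions whose coefficients are multiplicative, \emph{Trans. Amer. Math. Soc.} 364 (2012).
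\bibitem[BS]{BS} J. Bell and D. Smertnig, Mahler series with multiplicative coefficient sequences, arXiv:2603.23456.
\bibitem[Bra]{Bra} T. Braden, Hyperbolic localization of intersection cohomology, \emph{Transform. Groups} 8 (2003).
\bibitem[Che]{Che} K. Cheng, Banded quadratic digit functions along irreducible polynomials over finite fields, arXiv:2605.25877.
\bibitem[Del]{Del} P. Deligne, La conjecture de Weil. II, \emph{Publ. Math. IH\'ES} 52 (1980).
\bibitem[Dri]{Dri} V. Drinfeld, On the Grinberg--Kazhdan formal arc theorem, arXiv:math/0203263.
\bibitem[HM]{HM} D. Hast and V. Matei, Higher moments of arithmetic functions in short intervals: a geometric perspective, arXiv:1604.02067.
\bibitem[Hay]{Hay} D. R. Hayes, The expression of a polynomial as a sum of three irreducibles, \emph{Acta Arith.} 11 (1966).
\bibitem[Hoo]{Hoo} C. Hooley, On the number of points on a complete intersection over a finite field (with an appendix by N. Katz), \emph{J. Number Theory} 38 (1991).
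\bibitem[KK]{KK} O. Klurman and P. Kurlberg, A note on multiplicative automatic sequences, II, \emph{Bull. Lond. Math. Soc.} 52 (2020).
\bibitem[Kon]{Kon} J. Konieczny, On multiplicative automatic sequences, \emph{Bull. Lond. Math. Soc.} 52 (2020).
\bibitem[KLM]{KLM} J. Konieczny, M. Lema\'nczyk and C. M\"ullner, Multiplicative automatic sequences, \emph{Math. Z.} 300 (2022).
\bibitem[Lev]{Lev} N. Levinson, Transformation of an analytic function of several variables to a canonical form, \emph{Duke Math. J.} 28 (1961).
\bibitem[MR]{MR} C. Mauduit and J. Rivat, Sur un probl\`eme de Gelfond: la somme des chiffres des nombres premiers, \emph{Ann. of Math.} 171 (2010).
\bibitem[May]{May} J. Maynard, Primes with restricted digits, \emph{Invent. Math.} 217 (2019).
\bibitem[M\'er]{Mer} L. M\'erai, Rudin--Shapiro function along irreducible polynomials over finite fields, arXiv:2411.19012.
\bibitem[M\"ul]{Mul} C. M\"ullner, Automatic sequences fulfill the Sarnak conjecture, \emph{Duke Math. J.} 166 (2017).
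\bibitem[OS]{OS} A. Ostafe and I. E. Shparlinski, Counting irreducible polynomials with coefficients from thin subgroups, arXiv:2601.12968.
\bibitem[Por]{Por} S. Porritt, Irreducible polynomials over a finite field with restricted coefficients, arXiv:1711.06243.
\bibitem[Ric]{Ric} T. Richarz, Spaces with $\mathbb G_m$-action, hyperbolic localization and nearby cycles, arXiv:1611.01669.
\bibitem[Saw]{Saw} W. Sawin, Square-root cancellation for sums of factorization functions over short intervals in function fields, \emph{Duke Math. J.} 170 (2021).
\bibitem[SGA4]{SGA} M. Artin, A. Grothendieck and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Tome 3, Lecture Notes in Math. 305, Springer, 1973.
\bibitem[WZ]{WZ} D. Wan and D. Zhang, Betti number bounds for varieties and exponential sums, arXiv:2501.12623.
\end{thebibliography}

\end{document}
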